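# Asymptotic stability of the self-dual Nielsen–Olesen string

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the straight vortex string of the critically coupled abelian Higgs model on $\mathbb R^{1+3}$. For small, compactly supported Gevrey perturbations, without symmetry, we prove that every cross-section relaxes to a translated vortex at the rate $(t^2-y^2)^{-1/4}$, where $y$ is the coordinate along the string. The displacement of the string stays small. No spectral hypothesis is made, although the linearized operator has internal modes and threshold resonances. The proof adapts the distorted Fourier approach of Germain, Hani and Walsh. We first show that the wave operators depend analytically on the position of the vortex and construct the bilinear multipliers needed for normal forms. We then apply these tools to the string.

## 1. Introduction

### 1.1. The abelian Higgs model and its straight string

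Let $(t,y,x)$, $x\in\mathbb R^2$, be coordinates on Minkowski space, with signature $(-+++)$. Set $D_\mu=\partial_\mu-iA_\mu$ and $F=dA$. The critically coupled abelian Higgs equations are
$$D^\mu D_\mu\phi=-\tfrac12(1-|\phi|^2)\phi,\qquad \partial^\mu F_{\mu\nu}=-\operatorname{Im}(\bar\phi D_\nu\phi).\tag{1.1}$$
The degree one vortex $\Psi_*=(\Phi,\mathsf A)(x)$, extended with $A_t=A_y=0$, is a static solution. It is the Nielsen–Olesen string [18], the basic model of a cosmic string. We ask whether a perturbed string settles down again.

### 1.2. State of the art

In $1+2$ dimensions, linear and orbital stability of the vortex were proved by Gustafson and Sigal [11] and Gustafson [10], and slow motion was described by Stuart [22]. Asymptotic stability under equivariant perturbations, still in $1+2$ dimensions, is the subject of recent work of Lührmann, Palacios, Pusateri and Shahshahani. In $1+3$ dimensions, Czubak and Jerrard [7] justified the Nambu–Goto motion of thin strings on bounded time intervals. We know of no previous asymptotic stability theorem for the string.

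The closest global result is Cuccagna's stability theorem for the planar $\phi^4$ kink in $\mathbb R^{1+3}$ [6]. Waves trapped on that wall disperse in two directions, and the massive ones decay like $t^{-1}$. On a string they decay only like $t^{-1/2}$, and displacement waves need not decay at all [8]. Moreover, a uniformly excited string is parametrically unstable, according to the formal and numerical studies [2, 3].

### 1.3. Resonances along a string

Germain, Hani and Walsh [9] analyze quadratic interactions in the spectral representation of the operator with potential. They use its wave operator, and commutator bounds for it, to compare with the flat case. We follow that plan in the coordinates
$$t=\rho\cosh\theta,\qquad y=\rho\sinh\theta,\qquad e_0=\partial_\rho,\quad e_1=\rho^{-1}\partial_\theta,$$
which are used as in [16, 17, 6]. At fixed $\theta$, the problem is close to a Klein–Gordon system in $(\rho,x)$ with a quadratic coupling $\rho^{-1/2}$ and a slowly moving potential. Its energy is almost conserved if $\theta$-derivatives grow slowly. We prove that they do as follows.

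- Far from the core, quadratic terms are removed by Shatah's normal form [21].
- Internal modes and waves near the threshold have no three-wave resonance among themselves. One distorted bilinear multiplier removes all their interactions.
- Every other interaction contains a wave of higher energy, which enjoys local smoothing.
- The motion of the potential is removed, at low energy, by a localized translation and a localized Lorentz transformation.
- Derivatives of very high order are controlled by a shrinking Gevrey radius, as for instance in [5].

The argument uses neither a Fermi golden rule nor a resolvent expansion at the threshold.

### 1.4. Assumptions on the data

Fix $t_0\ge2$ and $M\geq1$. At $t=t_0$ we prescribe Cauchy data in the temporal gauge, satisfying the Gauss law. We assume that their difference $f$ from the data of the string satisfies:

- **H1.** $f$ is supported in $\{|(x,y)|\le t_0-1\}$.
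- **H2.** $\|\partial^\nu f\|_{L^\infty}\le\varepsilon_0M^{|\nu|}(|\nu|!)^{\sigma_0}$ for all $\nu$.

The Gauss law holds, for example, whenever the initial velocities vanish. By **H1**, the solution equals the string for $|y|\ge t-1$.

### 1.5. Obtained results: wave operators and translations

Let $\mathbb H$ be the transverse linearized operator, defined in §2.1 and written in the frame of §2.2. Let $\mathbb H_a$ be its translate by $a\in\mathbb R^2$. Translation conjugates $\mathbb H_a$ to $\mathbb H$, but differentiating it in $a$ loses a derivative. Wave operators avoid this loss.

**Theorem 1.1.** *There are unitary operators $\mathcal F_a$ with $\mathcal F_0=1$ and $\mathcal F_a\mathbb H_a=\mathbb H\mathcal F_a$ such that, for each integer $j$, the map $a\mapsto\mathcal F_a$ extends holomorphically near $0\in\mathbb C^2$ with values in the bounded operators on $H^j$.*

### 1.6. Obtained results: stability of the string

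Write $\Psi=(\phi,A_{x_1},A_{x_2})$ and $E=F_{ty}$. For $\alpha=0,1$, let $\Pi_\alpha=(D_{e_\alpha}\phi,F(e_\alpha,\partial_{x_1}),F(e_\alpha,\partial_{x_2}))$.

**Theorem 1.2.** *There is $\sigma_0>1$ with the following property. If **H1** and **H2** hold and $\varepsilon_0$ is small in terms of $t_0$ and $M$, the solution of (1.1) exists for all $t\ge t_0$. There is a smooth function $a(t,y)\in\mathbb R^2$ such that, after a gauge transformation, for $|y|\le t-1$,*
$$\|\Psi-\Psi_*(\cdot-a)\|_{H^1_x}+\|(\Pi_0,\Pi_1,E)\|_{L^2_x}\lesssim\varepsilon_0(t^2-y^2)^{-1/4},$$
$$|a|\lesssim\varepsilon_0,\qquad |e_0a|+|e_1a|\lesssim\varepsilon_0\rho^{-0.99}.$$
*The fields in the first line are also $O(\varepsilon_0\rho^{-0.49})$ in $L^\infty_x$.*

The rate is $t^{-1/2}$ on every cone $|y|\le ct$ with $c<1$, and at least $t^{-1/4}$ uniformly in $y$. We do not treat data of finite regularity, and we do not claim that $a$ converges.

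**Plan of the article.** Section 2 contains the linear theory and Section 3 the multilinear estimates. Section 4 reduces (1.1) to a semilinear system. Section 5 proves Theorem 1.2.

**Notation.** We write $\tau_af=f_a=f(\cdot-a)$ and $T_a=\tau_aT\tau_{-a}$. The gradient $\nabla$, the operator $D=-i\nabla$ in Fourier multipliers, inner products and Sobolev norms refer to $x$.

## 2. Tools from linear distorted Fourier analysis

### 2.1. The linearized operator

The Bogomolny map
$$\mathcal B(\Psi)=\big((D_{x_1}+iD_{x_2})\phi,\ \operatorname{curl}A-\tfrac12(1-|\phi|^2)\big)$$
is quadratic, and its second derivative $\mathcal B''$ is algebraic. Let $d_\Psi$ be its differential, let $G_\Psi n=(in\phi,\nabla n)$, and set $\mathcal D_\Psi=(d_\Psi,G_\Psi^*)$. We omit the subscript when $\Psi=\Psi_*$. Let $\mathsf D$ act as $\nabla-i\mathsf A$ on charged components and as $\nabla$ on the others.

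We use these classical facts [12, 22, 23].

- The vortex is smooth and equivariant, with $\mathcal B(\Psi_*)=0$, $|\Phi|<1$ and $\int(1-|\Phi|^2)=4\pi$.
- The functions $1-|\Phi|^2$ and $\mathsf D\Phi$ decay exponentially.
- The kernel of $\mathcal D$ is spanned over $\mathbb R$ by $N_j=\partial_j\Psi_*-G\mathsf A_j$, $j=1,2$, and $\langle N_j,N_k\rangle=\pi\delta_{jk}$.

By elliptic analyticity, $\Psi_*$ extends boundedly to a complex strip. By interpolation, the exponential decay persists in a smaller strip.

For a variation $(\varphi,b)$ put $c=-i(b_1+ib_2)$, and combine the last two components of $\mathcal D$ into a complex number. With $\bar{\mathsf D}=\mathsf D_1+i\mathsf D_2$,
$$\mathcal D(\varphi,c)=\big(\bar{\mathsf D}\varphi+\Phi c,\ (\partial_1-i\partial_2)c+\bar\Phi\varphi\big).$$
Since $\bar{\mathsf D}\Phi=0$, multiplying out gives $dG=0$ and
$$\mathbb H:=\mathcal D\mathcal D^*=\mathbb H_1\oplus\mathbb H_2\oplus\mathbb H_2,\qquad \mathbb H_1=1+\bar{\mathsf D}^*\bar{\mathsf D},\quad \mathbb H_2=-\Delta+|\Phi|^2 .$$
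The operator $\mathbb H_2$ has an eigenvalue below the threshold $1$. The operator $\mathbb H_1$ has the threshold resonances $\Phi$ and $\Phi/(x_1+ix_2)$.

Both $\mathbb H$ and $\mathcal D^*\mathcal D$ equal $-\mathsf D^2$ plus a multiplication operator, so both have commutator $-2\mathsf D_j$ with $x_j$. Computing $[\mathbb H,\mathcal Dx_j\mathcal D^*\mathbb H^{-1}]$ in two ways, we obtain
$$\mathsf D_j=-\tfrac12[\mathbb H,x_j],\qquad [\mathsf D_j,\mathcal D]\mathcal D^*\mathbb H^{-1}=\tfrac12\big[\mathbb H,[\mathcal D,x_j]\mathcal D^*\mathbb H^{-1}\big].\tag{2.1}$$

**Lemma 2.1.** *We have $\mathbb H\ge11/27$, and $\mathbb H$ has no eigenvalue in $(1,\infty)$.*

*Proof.* Clearly $\mathbb H_1\ge1$. For $\mu>0$, the sharp Hausdorff–Young inequality [4] and Hölder's inequality give
$$\|f\|_{L^4}^2\le(16/27)^{1/2}(4\pi\mu)^{-1/2}\langle(-\Delta+\mu)f,f\rangle .$$
Since $\|1-|\Phi|^2\|_{L^2}^2\le4\pi$, the choice $\mu=16/27$ yields $1-|\Phi|^2\le-\Delta+16/27$. This is the lower bound.

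Separation of variables reduces the eigenvalue equations to exponentially small perturbations of Bessel's equation. Above the threshold these have no nonzero $L^2$ solution. ∎

### 2.2. A class of operators

Because of its flux, $\mathsf A$ decays only like $|x|^{-1}$. We complexify all real vector spaces, so that a charged component becomes a pair $(\varphi,\bar\varphi)$. We express this pair in the unitary frame
$$(|\Phi|^2+g^2)^{-1/2}\begin{pmatrix}\Phi&-g\\ g&\bar\Phi\end{pmatrix},\qquad g=e^{-|x|^2}.$$
Outside the core this is a gauge transformation, up to exponentially small terms. Hence, in this frame, the coefficients of $\mathsf D$, $\mathcal D$ and $\mathcal B''$ are constants plus functions that are analytic and exponentially decaying in a strip. Also $\mathbb H-\mathbb H_\infty$ has order one, where $\mathbb H_\infty=1-\Delta$. We use this frame, or its translate, from now on.

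We say that $T\in\mathcal O^m_{\rm loc}$ if, for all integers $j,r$ and $p\in\{2,4\}$, the map $a\mapsto T_a$ extends holomorphically near $0$ with values in the bounded operators
$$\langle x\rangle^rW^{j+m,p}\to\langle x\rangle^{-r}W^{j,p}.$$
We say that $T\in\mathcal O^m$ if $T-T_\infty\in\mathcal O^m_{\rm loc}$ for a Fourier multiplier $T_\infty$ with symbol in $S^m$. These classes are stable under composition, with orders adding, and under commutation with $x$.

We call $T$ *regularizing* if $e^{c\langle D\rangle}Te^{c\langle D\rangle}$ is bounded on $L^2$ for some $c>0$. This property survives composition with $\mathcal O^m$. It makes $\tau_aT$ and $T\tau_a$ holomorphic in $a$.

Set $\omega=\mathbb H^{1/2}$ and $\Lambda=\operatorname{diag}(\omega,-\omega)$.

**Lemma 2.2.** *We have $\mathbb H^{-1}\in\mathcal O^{-2}$ and $\omega-\langle D\rangle\in\mathcal O^0_{\rm loc}$. If $h\in C_c^\infty$, then $h(\mathbb H)$ and $[h(\mathbb H),x]$ belong to $\mathcal O^0$ and are regularizing.*

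*Proof.* For $r\ge0$, the resolvent $(\mathbb H+r)^{-1}$ satisfies the usual elliptic bounds on polynomially weighted Sobolev spaces. By a Neumann series, so does $(\mathbb H_a+r)^{-1}$ for small complex $a$. The resolvent identity gives the first claim.

Next,
$$\omega-\langle D\rangle=\frac1\pi\int_0^\infty r^{1/2}\big[(\mathbb H_\infty+r)^{-1}-(\mathbb H+r)^{-1}\big]\,dr .$$
The first Born term has the Fourier kernel of $\mathbb H-\mathbb H_\infty$ divided by $\langle\xi\rangle+\langle\xi'\rangle$. It is a pseudodifferential operator in $\mathcal O^0_{\rm loc}$. The remaining integrand is $O(r^{-3/2})$ in that class.

By the Helffer–Sjöstrand formula, $h(\mathbb H)-h(\mathbb H_\infty)$ has a Schwartz kernel. The function $\cosh(r\omega)h(\mathbb H)f$ solves an elliptic system in $(r,x)$ with uniformly analytic coefficients. Thus $e^{c\langle D\rangle}h(\mathbb H)$ is bounded. Writing $h$ as a product of two cutoffs shows that $h(\mathbb H)$ is regularizing. The Schwartz kernel therefore extends boundedly to a complex strip, and it decreases rapidly in a smaller one. The remaining claims follow. ∎

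Fix smooth cutoffs $0\le\chi_1,\chi,\tilde\chi\le1$ on $[0,\infty)$. They equal $1$ up to $1.05$, $1.2$, $1.3$, and vanish beyond $1.1$, $1.3$, $1.4$, respectively. The same letters denote these functions of $\mathbb H$.

### 2.3. Smoothing estimates

Let $\mathcal L=i\Lambda-\chi_1$. It agrees with $i\Lambda$ on the range of $1-\chi$. Below, time norms are over an interval $I$ starting at $R$, and $\gamma\ge0$ is a constant. If $\gamma=0$ we take $F_3=0$.

**Lemma 2.3.** *If $(\partial_\rho-\mathcal L+\gamma)f=F_1+F_2+F_3$, then*
$$\begin{aligned}&\|f\|_{L^\infty H^j}+\gamma^{1/2}\|f\|_{L^2H^j}+\|\langle x\rangle^{-1}f\|_{L^2H^j}\\&\qquad\lesssim_j\|f(R)\|_{H^j}+\|\langle x\rangle F_1\|_{L^2H^j}+\|F_2\|_{L^1H^j}+\gamma^{-1/2}\|F_3\|_{L^2H^j}.\end{aligned}$$

*Proof.* Conjugating by $\omega^j$, we may take $j=0$. We use the limiting absorption principle for smooth long-range electromagnetic perturbations of the flat Laplacian without embedded eigenvalues [1, 13, 20]. Applied to $\mathbb H_1$ and $\mathbb H_2$, it states that for each $\lambda_0>1$,
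$$\|\langle x\rangle^{-1}(\mathbb H-\lambda^2)^{-1}\langle x\rangle^{-1}\|\lesssim|\lambda|^{-1},\qquad \operatorname{Re}\lambda\ge\lambda_0,\ \operatorname{Im}\lambda\ne0,$$
with locally Hölder continuous boundary values.

We claim that $\langle x\rangle^{-1}(z-\mathcal L)^{-1}\langle x\rangle^{-1}$ is uniformly bounded for $\operatorname{Re}z>0$. Split the spectrum of $\mathbb H$ smoothly into three parts.

- On $[0,1.05]$ we have $\chi_1=1$, and the resolvent has norm at most $1$.
- On $[1.02,3]$ we obtain Cauchy integrals of a compactly supported Hölder density along the smooth curves $\pm i\lambda-\chi_1(\lambda^2)$. These are bounded.
- On $[2,\infty)$ we use the bound above and $(\omega-\lambda)^{-1}=2\lambda(\mathbb H-\lambda^2)^{-1}+(\omega+\lambda)^{-1}$.

We conclude by Kato's argument [14]. Plancherel's theorem bounds the local norm of the solution generated by $F_1$. The energy inequality then bounds the first two norms for all sources. The same statements hold for $\mathcal L^*$. By duality they give the local norm of the solutions generated by $f(R)$, $F_2$ and $F_3$. ∎

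Fix $\zeta\in C_c^\infty(\{1/2<|x|<3\})$ equal to $1$ on $\{1\le|x|\le2\}$. For $\ell\ge1$, put
$$\mathsf v=D/\langle D\rangle,\qquad \Gamma=\ell^{-1/2}\zeta(x/\ell)\,\mathsf v .$$
The next estimate holds at all energies.

**Lemma 2.4.** *If $|I|\le\ell^2$ and $(\partial_\rho-i\Lambda+\gamma)f=\Gamma^*F_1+F_2+F_3$, then*
$$\begin{aligned}&\|f\|_{L^\infty L^2}+\gamma^{1/2}\|f\|_{L^2L^2}+\|\Gamma f\|_{L^2L^2}\\&\qquad\lesssim\|f(R)\|_{L^2}+\|F_1\|_{L^2L^2}+\|F_2\|_{L^1L^2}+\gamma^{-1/2}\|F_3\|_{L^2L^2}.\end{aligned}$$

*Proof.* Suppose that $h$ is bounded with all its derivatives and is constant near $0$. Symbolic calculus and Lemma 2.2 give, on $L^2$,
$$i[\omega,h(x/\ell)]=\ell^{-1}\mathsf v\cdot(\nabla h)(x/\ell)+O(\ell^{-2}).\tag{2.2}$$

Choose a convex radial function $g$ that vanishes near $0$, has bounded derivatives of all positive orders, and satisfies $\nabla^2g\ge\zeta^2$. Let $\mathcal Q$ be the symmetric part of $(\nabla g)(x/\ell)\cdot\mathsf v$, with opposite signs on the two blocks of $\Lambda$. Then
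$$i[\Lambda,\mathcal Q]\ge\Gamma^*\Gamma-C\ell^{-2},\qquad \|\Gamma\mathcal Qf\|\lesssim\|\Gamma f\|+\ell^{-3/2}\|f\|.$$
Differentiate $\|f\|^2+c\langle\mathcal Qf,f\rangle$, with $c$ small, and apply Gronwall's inequality. ∎

In both lemmas, linearity shows that the contribution of the data to $\|f(\rho)\|$ carries the factor $e^{-\gamma(\rho-R)}$.

### 2.4. The wave operator: proof of Theorem 1.1

The wave operator $\Omega=\operatorname{s-lim}_{r\to\infty}e^{ir\omega}e^{-ir\langle D\rangle}$ exists and is complete, by the Kato–Birman theorem and the invariance principle [19]. The spectrum above $1$ is absolutely continuous, so $1-\Omega\Omega^*=(1-\Omega\Omega^*)\chi$. Set
$$\mathcal F_a=\Omega\Omega_a^*+(1-\Omega\Omega^*)\tau_{-a}.$$
This operator is unitary and intertwines as stated. Its second term is holomorphic by Lemma 2.2. For the same reason, so is $\Omega_a\chi(\mathbb H_\infty)=\tau_a\tilde\chi\,\Omega\,\chi(\mathbb H_\infty)\tau_{-a}$.

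Let $h=1-\chi(\mathbb H_\infty)$, and let $\mathcal L$ stand for its upper block. By intertwining, $\Omega_ah=e^{r\mathcal L_a}\Omega_ae^{-ir\langle D\rangle}h$. The semigroup is contractive, and $(\Omega_a-1)e^{-ir\langle D\rangle}\to0$ strongly. Hence
$$\Omega_ah=h+\operatorname*{s-lim}_{T\to\infty}\int_0^Te^{r\mathcal L_a}(\mathcal L_a-\mathcal L_\infty)e^{-ir\langle D\rangle}h\,dr .$$

For small complex $a$, the difference $\mathcal L_a-\mathcal L$ is a small localized operator, so Lemma 2.3 holds for $\mathcal L_a$. Together with the free estimate $\|\langle x\rangle^{-1}e^{-ir\langle D\rangle}hf\|_{L^2L^2}\lesssim\|f\|$, it bounds the integrals uniformly in $T$ and $a$. They are holomorphic in $a$, and Vitali's theorem shows that the limit is too.

This proves the theorem on $L^2$. For $H^j$, use $\mathcal F_a=\omega^{-j}\mathcal F_a\omega_a^j$. ∎

## 3. Multilinear analysis

### 3.1. Bilinear multipliers

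Let $Z=W^{m,4}$ and $s=m+2$, where $m$ is a sufficiently large absolute integer. A bilinear map $B$ is *tame* if
$$\|B(f,g)\|_{H^{-1}}\lesssim\min\big(\|f\|_{H^{-1}}\|g\|_Z,\ \|f\|_Z\|g\|_{H^{-1}}\big),$$
$$\|B(f,g)\|_{H^s}\lesssim\|f\|_{H^s}\|g\|_Z+\|f\|_Z\|g\|_{H^s}.$$
It is *localized* if $\langle x\rangle B(\langle x\rangle\,\cdot,\langle x\rangle\,\cdot)$ is tame.

A map is *elementary* if it is a finite sum of terms $T_0(T_1f\cdot T_2g)$ with $T_i\in\mathcal O^0$. Some components may be numbers rather than functions. For these we also allow pairing with, and multiplication by, functions that are analytic and exponentially decaying in a strip. Elementary maps are tame and send $Z\times Z$ to $Z$.

**Lemma 3.1.** *Let $Q$ be elementary, with functions as arguments and values. There are a translation invariant tame map $M_\infty$ and a localized map $Q^{\rm loc}$ such that*
$$M_\infty(i\Lambda f,g)+M_\infty(f,i\Lambda g)-i\Lambda M_\infty(f,g)=Q(f,g)-Q^{\rm loc}(f,g).$$
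*The translate $Q_a^{\rm loc}$ is holomorphic in $a$ near $0$, as a localized map.*

*Proof.* Replacing each $T_i$ by $T_{i,\infty}$ gives a bilinear Fourier multiplier $Q_\infty$, and $Q-Q_\infty$ is localized. Obtain $M_\infty$ by dividing each entry of the symbol of $Q_\infty$ by $i$ times the corresponding phase $\pm\langle\xi_1\rangle\pm\langle\xi_2\rangle\pm\langle\xi_1+\xi_2\rangle$.

The inequality $\langle\xi\rangle+\langle\xi'\rangle-\langle\xi+\xi'\rangle\ge\langle\xi\rangle-|\xi|$ shows that each phase has modulus at least $c/\min_i\langle\xi_i\rangle$. Its derivatives are bounded. So the symbol $b$ of $M_\infty$ satisfies
$$|\partial^\nu b|\lesssim\min_i\langle\xi_i\rangle^{C_\nu}.\tag{3.1}$$

Fourier inversion of $b\langle\xi_2\rangle^{-m'}$ in $\xi_2$, with $m'$ large and even, gives
$$M_\infty(f,g)=\int b_z(D)f\cdot\tau_z\langle D\rangle^{m'}g\,dz,\qquad \|b_z\|_{L^\infty}\lesssim\langle z\rangle^{-3}.$$
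Thus $M_\infty:L^2\times Z\to L^2$, and likewise with the arguments exchanged. Multiplying $b$ by $\langle\xi_1\rangle/\langle\xi_1+\xi_2\rangle$ preserves the bounds in terms of $\langle\xi_2\rangle$, which gives the $H^{-1}$ estimate. The $H^s$ estimate follows from a Littlewood–Paley decomposition, placing the higher frequency in $L^2$.

Every further term in $Q^{\rm loc}$ contains $\Lambda-\Lambda_\infty\in\mathcal O^0_{\rm loc}$. Polynomial weights can be moved onto this operator, because doing so only differentiates $b$ and preserves (3.1). ∎

**Lemma 3.2.** *For any tame $B$ there is a bounded map $M_{\rm lo}=\tilde\chi M_{\rm lo}:L^2\times L^2\to L^2$ such that*
$$M_{\rm lo}(i\Lambda f,g)+M_{\rm lo}(f,i\Lambda g)-i\Lambda M_{\rm lo}(f,g)=\chi B(\tilde\chi f,\tilde\chi g).$$

*Proof.* The function
$$\Xi(r)=e^{ir\Lambda}\chi B(e^{-ir\Lambda}\tilde\chi f,e^{-ir\Lambda}\tilde\chi g)$$
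is bounded. By Lemma 2.1, its Fourier transform is supported in the set of sums $\pm\lambda_0\pm\lambda_1\pm\lambda_2$ with $\sqrt{11/27}\le\lambda_i\le1.2$. This compact set avoids $0$, since $2\sqrt{11/27}>1.2$.

Choose a Schwartz function $h$ with $\int h'(r)e^{ir\lambda}dr=1$ for $\lambda$ near that set, and put $M_{\rm lo}=\int h\,\Xi\,dr$. The left side of the identity is $-\int h\,\Xi'=\int h'\,\Xi=\Xi(0)$. ∎

Finally, for an operator $C$ put $C^\sharp=\Lambda C+C\Lambda$. Then $[\Lambda,C^\sharp]=[\mathbb H,C]$. For a scalar $c(\rho)$, it follows that
$$c[\mathbb H,C]f=(\partial_\rho-i\Lambda)(icC^\sharp f)-ic'C^\sharp f-icC^\sharp(\partial_\rho-i\Lambda)f .\tag{3.2}$$

### 3.2. Gevrey norms

Let $\kappa>0$ be a small absolute constant, $\sigma=1+\kappa$ and $\sigma_0=1+\kappa/2$. We write $R^{b+}$ for $R^{b+C\kappa}$ with $C$ absolute. We take $\kappa$ so small that every such $C\kappa$ is below $1/100$.

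Fix a large $L$. For $R\gg L$, let $I=[R,R']\subset[R,LR]$ and $K=\ell=R^{3/5}$. Define
$$\gamma_k=\frac{k\kappa\log L}{(L-1)R},\qquad f_k=e^{-\gamma_k(\rho-R)}\frac{R^{-\kappa k}}{(k!)^\sigma}\,\partial_\theta^kf .$$
At $\rho=LR$ these weights agree with the initial weights of the next interval. An equation for $f$ becomes an equation for $f_k$ with damping $\gamma_k$.

Let $J$ range over the $\theta$-intervals of length $R^{-\kappa}$. For a Banach space $X$, let $X_J$ have the squared norm $|J|^{-1}\int_J(\|f\|_X^2+|J|^2\|\partial_\theta f\|_X^2)\,d\theta$. Put
$$\|f\|_{\mathfrak A(X)}=\sum_k\sup_J\Big(\|f_k\|_{L^\infty_IX_J}+(k/R)^{1/2}\|f_k\|_{L^2_IX_J}\Big),$$
$$\|f\|_{\mathfrak L(X)}=\sum_{k\le K}\sup_J\|f_k\|_{L^2_IX_J},$$
$$\|f\|_{\mathfrak S(X)}=\sum_{k\le K}\sup_J\inf_{f_k=f'+f''}\Big(\|f'\|_{L^1_IX_J}+\big(\tfrac R{k+1}\big)^{1/2}\|f''\|_{L^2_IX_J}\Big).$$
Let $\mathfrak A'$ denote the sum $\mathfrak A$ restricted to $k\le K+1$.

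We have $(fg)_k=\sum_i\binom ki^{1-\sigma}f_ig_{k-i}$ and $\sqrt k\le\sqrt i+\sqrt{k-i}$. Therefore any bounded bilinear map acts as
$$\mathfrak A\times\mathfrak A\to\mathfrak A,\qquad\mathfrak A'\times\mathfrak A'\to\mathfrak A',\qquad \mathfrak A'\times\mathfrak L\to\mathfrak L,$$
$$\mathfrak A'\times\mathfrak S\to\mathfrak S,\qquad\mathfrak L\times\mathfrak L\to\mathfrak S .$$
In particular, holomorphic maps may be evaluated on elements that are small in $\mathfrak A$. Also $\|f\|_{\mathfrak S}\lesssim R^{1/2}\|f\|_{\mathfrak L}\lesssim R\|f\|_{\mathfrak A'}$.

Since $(\partial_\theta f)_k$ is $O(R^\kappa(k+1)^\sigma)$ times $f_{k+1}$,
$$\begin{gathered}\|\partial_\theta f\|_{\mathfrak A'}\lesssim R^{3/5+}\|f\|_{\mathfrak A},\qquad \|\partial_\theta f\|_{\mathfrak L}\lesssim R^{4/5+}\|f\|_{\mathfrak A'},\\ \|\partial_\theta f\|_{\mathfrak S}\lesssim R^{1+}\|f\|_{\mathfrak A'}.\end{gathered}\tag{3.3}$$

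The transverse norm will be
$$\|f\|_{\mathcal H}=\|f\|_{H^{-1}}+R^{-\kappa}\|f\|_{H^s}.$$
For numbers it is the absolute value.

## 4. Reduction of the equations

### 4.1. Covariant variables

Write $D_\alpha=D_{e_\alpha}$. The transverse energy density differs from $\frac12|\mathcal B|^2$ by a divergence. So (1.1) and the Bianchi identity read
$$\begin{gathered}(D_0+\rho^{-1})\Pi_0-D_1\Pi_1=-d_\Psi^*\mathcal B,\qquad (D_0+\rho^{-1})\Pi_1-D_1\Pi_0=-G_\Psi E,\\ D_\alpha\mathcal B=d_\Psi\Pi_\alpha,\qquad e_\alpha E=G_\Psi^*\Pi_{1-\alpha}.\end{gathered}\tag{4.1}$$

We take as unknowns $W=(\mathcal B,E)$ and $V_\alpha=D_\alpha W=(V^{\mathcal B}_\alpha,V_\alpha^E)$. Using the Bogomolny defect as an unknown is familiar from other self-dual problems, for example [15]. Differentiating the second line of (4.1) gives
$$\begin{aligned}(D_0+\rho^{-1})V_0-D_1V_1={}&-(d_\Psi d_\Psi^*\mathcal B,\ G_\Psi^*G_\Psi E)\\&+\big(\mathcal B''(\Pi_0,\Pi_0)-\mathcal B''(\Pi_1,\Pi_1),\ 2\operatorname{Im}(\overline{D_0\phi}D_1\phi)\big).\end{aligned}\tag{4.2}$$
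Moreover, $(D_0+\rho^{-1})V_1-D_1V_0$ is $-iE$ times the charged component of $W$.

### 4.2. Gauge and modulation

As in [22], at each $(\rho,\theta)$ we choose a gauge and a point $a$ such that
$$\Psi=(\Psi_*)_a+u,\qquad G_a^*u=0,\qquad \langle u,(N_j)_a\rangle=0 .\tag{4.3}$$
To do so, take the gauge function $h-\int_0^1a\cdot\mathsf A(x-ra)\,dr$ with $h\in H^{s+3}$. Then $u\in H^{s+2}$ depends analytically on $(\Psi,h,a)$. The linearization of the two conditions in $(h,a)$ is $(\mathbb H_2h,\pi a)$, which is invertible. The implicit function theorem gives (4.3), and the decomposition continues smoothly while $u$ and $a$ are small.

Write $A(e_\alpha)=n_\alpha-e_\alpha a\cdot\mathsf A_a$ and $\nabla_\alpha=e_\alpha+e_\alpha a\cdot(\nabla-\mathsf D_a)$. The formula for $\nabla_\alpha$ is unchanged in the translated frame of §2.2. On charged components $D_\alpha=\nabla_\alpha-in_\alpha$, and
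$$\Pi_\alpha=-e_\alpha a\cdot N_a+\nabla_\alpha u-G_\Psi n_\alpha .\tag{4.4}$$
Set
$$p_\alpha=-\pi^{-1}\langle\Pi_\alpha,N_a\rangle\in\mathbb R^2,\qquad U=\rho^{1/2}(\omega_aW,V_0,V_1,p_0,p_1).$$

The letter $\mathcal N$ denotes any holomorphic function of $(a,\rho^{-1/2}U)$ near $0$, with values in $H^s$ or in the numbers, that has two properties:

- it vanishes to second order in $U\in H^s$;
- its quadratic and cubic terms have the forms $B_a(\cdot,\cdot)$ and $\sum B_a(B'_a(\cdot,\cdot),\cdot)$, with $B,B'$ elementary.

**Proposition 4.1.** *We have $e_\alpha a=p_\alpha+\mathcal N$, $V_1=e_1W+\mathcal N$, and*
$$\begin{gathered}\partial_\rho(\omega_aW)=\omega_aV_0+\mathcal N,\qquad(\partial_\rho+\rho^{-1})V_0=-\mathbb H_aW+e_1V_1+\mathcal N,\\(\partial_\rho+\rho^{-1})V_1=e_1V_0+\mathcal N,\qquad(\partial_\rho+\rho^{-1})p_\alpha=e_1p_{1-\alpha}+\mathcal N .\end{gathered}\tag{4.5}$$

*Proof.* By (4.1), (4.3) and (4.4),
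$$\begin{aligned}u&=\mathcal D_a^*\mathbb H_a^{-1}\big(\mathcal B-\tfrac12\mathcal B''(u,u),0\big),\\
\Pi_\alpha&=-p_\alpha\cdot N_a+\mathcal D_a^*\mathbb H_a^{-1}\big[(V_\alpha^{\mathcal B},V^E_{1-\alpha})-(\mathcal D_\Psi-\mathcal D_a)\Pi_\alpha\big],\\
(\mathbb H_2)_an_\alpha&=-G_a^*\Pi_\alpha+[G_a^*,\nabla_\alpha]u-G_a^*(G_\Psi-G_a)n_\alpha,\\
\pi(p_\alpha-e_\alpha a)&=\langle u,\nabla_\alpha N_a\rangle+\langle(G_\Psi-G_a)n_\alpha,N_a\rangle .\end{aligned}\tag{4.6}$$
Here $\mathcal D_\Psi-\mathcal D_a$ and $G_\Psi-G_a$ are multiplications by components of $u$. The terms $[G_a^*,\nabla_\alpha]$ and $\nabla_\alpha N_a$ are $e_\alpha a$ times exponentially decaying functions.

Iteration therefore solves (4.6) for $(u,\Pi_\alpha,n_\alpha,e_\alpha a)$ as convergent power series in $\rho^{-1/2}U$. In these series $u$ and $n_\alpha$ gain two derivatives, and $\Pi_\alpha$ gains one.

Substitute them into the equations for $W$ and $V_\alpha$. No derivative is lost. Writing operators of order one as $T_0+\sum T_j\partial_j$ with $T_j\in\mathcal O^0$, and using the Leibniz rule, puts the Taylor terms in the stated form. For $p_\alpha$, pair the first line of (4.1) with $N_a$ and use $\mathcal D_aN_a=0$. ∎

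### 4.3. The terms due to the motion

Define $\psi=(\psi_+,\psi_-)$ by $\psi_\pm=\rho^{1/2}(V_0+W/2\rho\pm i\omega_aW)$. Then
$$(\partial_\rho-i\Lambda_a)\psi=\rho^{1/2}e_1V_1-\tfrac14\rho^{-3/2}W+\rho^{1/2}\mathcal N+\rho^{-1/2}\mathcal N .\tag{4.7}$$

**Lemma 4.2.** *Up to terms with an extra factor $\rho^{-1}$, the part of (4.7) that is bilinear in $p$ and $\psi$ is $p\cdot\mathcal T_a\psi=\sum p_\alpha^j(\mathcal T_j^\alpha)_a\psi$. Here $\mathcal T_j^\alpha\in\mathcal O^0_{\rm loc}$, and*
$$\mathcal T_j^0+\partial_j=\mathsf D_j+[\mathbb H,C_j^0],\qquad \mathcal T^1_j=[\mathbb H,C_j^1],\qquad C_j^\alpha\in\mathcal O^0 .$$

*Proof.* At linear order, $p$ enters (4.6) only through $e_\alpha a$ and $\Pi_\alpha$.

Consider first the contributions of $\nabla_0$ and $\partial_\rho\omega_a$. They are $p_0\cdot(\mathsf D-\nabla)$ acting on $V_0$ and $p_0\cdot(\omega\mathsf D\omega^{-1}-\nabla)$ acting on $\omega W$. Both are localized of order zero. By (2.1),
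$$\omega\mathsf D_j\omega^{-1}=\mathsf D_j-\tfrac12\big[\mathbb H,[\omega,x_j]\omega^{-1}\big].$$

The other contributions come from the last line of (4.2). Gauge covariance gives
$$[\mathsf D_j,\mathcal D](\varphi,b)=\big(\mathcal B''(N_j,(\varphi,b)),\ \operatorname{Im}(\overline{\mathsf D_j\Phi}\,\varphi)\big).$$
By (4.6), each of these contributions is therefore $\pm2p^j_\alpha$ times a block of $[\mathsf D_j,\mathcal D]\mathcal D^*\mathbb H^{-1}$, applied to $V_0$. The blocks refer to the splitting $W=(\mathcal B,E)$, which commutes with $\mathbb H$. So (2.1) applies to each block. ∎

### 4.4. Momentum

Let $T_{\mu\nu}$ be the stress tensor, and set $P_\alpha^j=-\pi^{-1}\int T(e_\alpha,\partial_{x_j})\,dx$. Conservation of momentum says $\rho\partial_\rho(\rho P_0)=\partial_\theta(\rho P_1)$. Put
$$\beta=\int_{-\infty}^\theta\rho P_0\,d\theta',\qquad q_\alpha=\rho(P_\alpha-e_\alpha a),\qquad \mathbf a=(a,\beta),\qquad \bar p=(e_1\beta,e_1a).$$
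Then $\beta_\theta=\rho a_\rho+q_0$ and $\rho\beta_\rho=a_\theta+q_1$, so that
$$(\rho\partial_\rho\mp\partial_\theta)(a\pm\beta)=\pm q_1-q_0 .\tag{4.8}$$

The density $T(e_\alpha,\partial_{x_j})$ is the scalar product of $\Pi_\alpha$ with $(D_{x_j}\phi,F_{x_jx_1},F_{x_jx_2})$, plus a product of $E$ with a component of $\Pi_{1-\alpha}$. The second vector equals $(N_j)_a$ plus terms linear in $(u,\nabla u)$ or quadratic in $u$. Together with the last line of (4.6), this gives
$$q_\alpha,\ \rho(p_\alpha-\bar p_\alpha)=\mathsf q_a(U,U)+O(\rho^{-1/2}\|U\|_{H^s}^3).\tag{4.9}$$
The forms $\mathsf q_a$ are bounded on $H^{-1}\times H^{-1}$, since that norm controls the linear parts of $\Pi,E$ in $L^2$ and of $u,n$ in $H^1$. All terms are holomorphic.

## 5. Stability of the string

### 5.1. The a priori estimate

On a bounded range of $\rho$ we truncate all sums over $k$ at some $k_*>K+3$. The norms are then finite and continuous in $R'$. No estimate below involves an index above $k_*$ or depends on $k_*$.

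Define
$$\mathsf N(R)=\sum_k\sup_J\|U_k(R)\|_{\mathcal H_J}+\sum_k(k+1)\sup_J\|\mathbf a_k(R)\|_J .$$
Put $\psi_{\rm lo}=\chi_a\psi$, $\psi_{\rm hi}=\psi-\psi_{\rm lo}$ and $Y_0=\tau_{-a}\psi_{\rm lo}=\chi\tau_{-a}\psi$. Let
$$\begin{aligned}\mathsf X={}&\|U\|_{\mathfrak A(\mathcal H)}+\sum_k(k+1)\sup_{J,\rho}\|\mathbf a_k\|_J\\&+\|\langle x\rangle^{-1}\psi_{\rm hi}\|_{\mathfrak L(\mathcal H)}+\|\Gamma Y_0\|_{\mathfrak L(L^2)} .\end{aligned}$$

**Proposition 5.1.** *Suppose that $\mathsf N(R)\le\varepsilon$ and $\mathsf X\le C_1\varepsilon$, with $R$ large and $\varepsilon$ small in terms of $L$ and $C_1$. Let $\varepsilon_*=\varepsilon(\varepsilon+R^{-1/20})$. Then*
$$\mathsf X\le C(L)\varepsilon+C\varepsilon_* .$$
*Moreover, there are $r_k\ge0$ with $\sum r_k\le C\varepsilon_*$ such that, for $f=U_k$ and $f=(k+1)\mathbf a_k$,*
$$\sup_J\|f(\rho)\|_{\mathcal H_J}\le C_0e^{-\gamma_k(\rho-R)}\sup_J\|f(R)\|_{\mathcal H_J}+r_k .\tag{5.1}$$
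*Here $C_0$ is absolute and $C$ depends on $L$ and $C_1$.*

A source is *acceptable* if its $\mathfrak S(\mathcal H)$ norm is $O(\varepsilon_*)$. A change of unknown of size $O(\varepsilon_*)$ in the norms of $\mathsf X$ does not affect the conclusions. Since $\|a\|_{\mathfrak A}\lesssim\varepsilon$, replacing $T_a$ by $T$ in the definition of an unknown costs $O(\varepsilon^2)$ in $\mathfrak A$.

### 5.2. A priori estimates: proof of Proposition 5.1

#### 5.2.1. The center

By (4.9), $\|q\|_{\mathfrak A}\lesssim\varepsilon^2$. Integrate the equation for $(a\pm\beta)_k$ obtained from (4.8) along characteristics. The supremum over $J$ is translation invariant, and the damping contributes a factor $O(1/(k+1))$ to the source. This proves the assertions about $\mathbf a$.

The weight $k+1$ in $\mathsf X$ pays for one derivative of $\mathbf a$, up to $R^{0+}$. Hence $\|\partial_\theta\mathbf a\|_{\mathfrak L}\lesssim\varepsilon R^{1/2+}$ and $\|\partial_\theta\mathbf a\|_{\mathfrak A'}\lesssim\varepsilon K^{1/2}R^{0+}$. Using (4.8), (4.9) and (3.3), we get
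$$\begin{gathered}\|\bar p\|_{\mathfrak L}\lesssim\varepsilon R^{-1/2+},\qquad \|\bar p\|_{\mathfrak A'}+\|\partial_\rho\bar p\|_{\mathfrak S}\lesssim\varepsilon R^{-7/10+},\\ \|p-\bar p\|_{\mathfrak A}+\|a_\rho-\bar p_0\|_{\mathfrak A}\lesssim\varepsilon^2R^{-1}.\end{gathered}\tag{5.2}$$

Similarly, $V_1=e_1W+\mathcal N$ and (3.3) give, in $H^s$,
$$\begin{gathered}\|\rho^{1/2}V_1\|_{\mathfrak A'}+\|\rho^{1/2}e_1V_1\|_{\mathfrak S\cap\mathfrak L}\lesssim\varepsilon R^{-2/5+},\\ \|\rho^{1/2}e_1W\|_{\mathfrak S}\lesssim\varepsilon R^{0+}.\end{gathered}\tag{5.3}$$
In particular, the components $\rho^{1/2}(V_1,p)$ of $U$ are $O(\varepsilon_*)$ in $\mathfrak A'$. For $k\le K$ it remains only to estimate $\psi$.

#### 5.2.2. Derivatives of order $k>K$

Apply $\mathcal F_a$ to the function components of $U$, and call the result $U^\sharp$. By Theorem 1.1 and (4.5), it solves
$$\partial_\rho U^\sharp=\mathcal AU^\sharp+Se_1U^\sharp+F,\qquad\|F\|_{\mathfrak A(\mathcal H)}\lesssim\varepsilon R^{-1/2+}.$$
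Here $\mathcal A$ is a skew-adjoint matrix with entries $0,\pm\omega$, and $S$ is a constant symmetric matrix. Neither depends on $a$. The terms $(e_\alpha a\cdot\partial_a\mathcal F_a)U$ are included in $F$, because $e_\alpha a=p_\alpha+\mathcal N$ and $\partial_a\mathcal F_a$ is bounded.

Multiply the equation for $U_k^\sharp$ by a cutoff adapted to $J$. This adds a source of size $R^{-1+\kappa}U_k^\sharp$. Now use the energy estimate with damping $\gamma_k\sim k/R$. The sources contribute $O(R/k)$ times the $k$-th term of their $\mathfrak A$ norm. The sum over $k>K$ is $O(\varepsilon R^{-1/10+})$, as required.

From now on $k\le K$.

#### 5.2.3. Dispersion

By (4.7), (5.2), (5.3) and the local norm in $\mathsf X$,
$$\|(\partial_\rho-i\Lambda_\infty)\psi_{\rm hi}\|_{\mathfrak L(H^s)}\lesssim\varepsilon R^{0+}.$$
Divide $I$ into $O(R^{1/2})$ intervals $I'$ of length at most $T=R^{1/2}$. We use the Strichartz estimate $\|e^{ir\langle D\rangle}f\|_{L^4(\mathbb R^{1+2})}\lesssim\|f\|_{H^{1/2}}$. If $(\partial_\rho-i\Lambda_\infty+\gamma)f=F$, it gives
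$$\|f\|_{L^2_{I'}Z}\lesssim T^{1/4}\big(\|f(\inf I')\|_{H^s}+T^{1/2}\|F\|_{L^2_{I'}H^s}\big).$$
Summing squares, we obtain $\|\psi_{\rm hi}\|_{\mathfrak L(Z)}\lesssim\varepsilon R^{3/8+}$. Since $\chi:H^{-1}\to Z$ is bounded, it follows that
$$\|U\|_{\mathfrak L(Z)}\lesssim\varepsilon R^{1/2}.\tag{5.4}$$

Consequently, if $B$ is tame and $B'$ is elementary,
$$\begin{gathered}\|\rho^{-1/2}B(U,U)\|_{\mathfrak L(\mathcal H)}\lesssim\varepsilon^2,\\ \|\rho^{-1}B(B'(U,U),U)\|_{\mathfrak S(\mathcal H)}\lesssim R^{-1}\|U\|_{\mathfrak L(Z)}^2\|U\|_{\mathfrak A(\mathcal H)}\lesssim\varepsilon^3.\end{gathered}\tag{5.5}$$

#### 5.2.4. Decomposition of the nonlinearity

The following terms of (4.7) are acceptable.

- The linear terms on the right, by (5.3).
- The cubic terms, by (5.5).
- The terms of higher degree and those with an extra factor $\rho^{-1}$, which are $O(\varepsilon^2R^{-3/2+})$ in $\mathfrak A$.
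- The terms quadratic in $p$, and the error made in replacing $p$ by $\bar p$ in Lemma 4.2, by (5.2).
- The quadratic terms containing $V_1$. For these, insert $V_1=e_1W+\mathcal N$. The first part is $O(\varepsilon^2R^{-1/2+})$ in $\mathfrak S$ by (5.3), and the second has degree at least three.

Thus, with $Q$ elementary,
$$(\partial_\rho-i\Lambda_a)\psi=\rho^{-1/2}Q_a(\psi,\psi)+\bar p\cdot\mathcal T_a\psi+\text{acceptable}.\tag{5.6}$$

Let $\tilde\psi=\psi-\rho^{-1/2}M_\infty(\psi,\psi)$, with $M_\infty$ from Lemma 3.1. The correction is $O(\varepsilon^2R^{-1/2+})$ in $\mathfrak A(\mathcal H)$ and $O(\varepsilon^2)$ in $\mathfrak L(\mathcal H)$. Inserting (5.6) into $M_\infty$ produces cubic terms, covered by (5.5), and terms that gain $R^{-1/2+}$. Hence
$$(\partial_\rho-i\Lambda_a)\tilde\psi=\rho^{-1/2}Q^{\rm loc}_a(\psi,\psi)+\bar p\cdot\mathcal T_a\psi+\text{acceptable}.\tag{5.7}$$

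#### 5.2.5. High energies

Let $f=(1-\chi_a)\tilde\psi$. Since $\chi_1(1-\chi)=0$,
$$\begin{aligned}(\partial_\rho-\mathcal L)f={}&(\mathcal L_a-\mathcal L)f+a_\rho\cdot[\nabla,\chi_a]\tilde\psi\\&+(1-\chi_a)\big(\rho^{-1/2}Q_a^{\rm loc}(\psi,\psi)+\bar p\cdot\mathcal T_a\psi\big)+\text{acceptable}.\end{aligned}$$
Every displayed source is localized. After multiplication by $\langle x\rangle$, each is $O(\varepsilon^2)$ in $\mathfrak L(\mathcal H)$. For the first, use $\|a\|_{\mathfrak A}\lesssim\varepsilon$ and the local norm in $\mathsf X$. For the others, use (5.2) and (5.5).

Lemma 2.3, applied to each $f_k$, gives the required energy and local bounds for $\psi_{\rm hi}$.

#### 5.2.6. Low energies: normal forms

In the remaining two steps, sources are measured in $\mathfrak S(L^2)$. Apply $\chi\tau_{-a}$ to (5.7). By Lemma 4.2, (5.2) and the identity $[\chi,\mathsf D_j]=-\frac12[\mathbb H,[\chi,x_j]]$,
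$$\begin{aligned}(\partial_\rho-i\Lambda)\chi\tau_{-a}\tilde\psi={}&\rho^{-1/2}\chi\tau_{-a}Q_a^{\rm loc}(\psi,\psi)+\bar p_0\cdot\mathsf DY_0\\&+\bar p\cdot[\mathbb H,C']\tau_{-a}\psi+\text{acceptable},\end{aligned}$$
where the operators $C'$ are regularizing.

The quadratic terms containing $\psi_{\rm hi}$ are acceptable. Indeed, their norm is at most
$$CR^{-1/2}\|\langle x\rangle^{-1}\psi_{\rm hi}\|_{\mathfrak L(H^{-1})}\|\psi\|_{\mathfrak L(Z)}\lesssim\varepsilon^2 .$$
The remaining quadratic term is $\rho^{-1/2}\chi Q^{\rm loc}(Y_0,Y_0)$. We remove it by subtracting $\rho^{-1/2}M_{\rm lo}(Y_0,Y_0)$, using Lemma 3.2. The errors are acceptable because, by (5.5) and (5.6), $(\partial_\rho-i\Lambda)Y_0$ is the sum of an acceptable term and a term that is $O(\varepsilon^2)$ in $\mathfrak L$.

We remove the commutator term by (3.2). Its errors are acceptable by (5.2), (5.5) and (5.6).

We obtain $Y=Y_0+Y_1$ such that
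$$\begin{gathered}(\partial_\rho-i\Lambda)Y=a_\rho\cdot\mathsf DY+F,\\ \|e^{c\langle D\rangle}F\|_{\mathfrak S}\lesssim\varepsilon_*,\qquad \|e^{c\langle D\rangle}Y_1\|_{\mathfrak A'}\lesssim\varepsilon R^{-1/2+}.\end{gathered}\tag{5.8}$$
The exponential factors are allowed because every term passes through a regularizing operator.

#### 5.2.7. Low energies: the transport term

The term $a_\rho\cdot\mathsf DY$ fails to be acceptable by a factor $R^{0+}$. We therefore follow the center only in the region $|x|\lesssim\ell$. Let $\eta(x)=\eta_0(x/\ell)$, where $\eta_0=1$ for $|x|\le1$ and $\eta_0=0$ for $|x|\ge2$. Set
$$\tilde Y=\eta Y+(1-\eta)\tau_aY .$$
By (5.8),
$$(\partial_\rho-i\Lambda_a)\tau_aY=a_\rho\cdot(\mathsf D_a-\nabla)\tau_aY+\tau_aF .$$
Localized operators multiplied by $1-\eta$ are $O(\ell^{-2})$, and $R\ell^{-2}=R^{-1/5}$. Hence
$$(\partial_\rho-i\Lambda)\tilde Y=-i[\Lambda,\eta](1-\tau_a)Y+\eta\,\bar p_0\cdot\mathsf DY+\text{acceptable}.\tag{5.9}$$

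*The first term.* Write $(1-\tau_a)\tilde\chi(\mathbb H_\infty)=b(a,D)\cdot\mathsf v$. The symbol $b$ is smooth, compactly supported, holomorphic in $a$, and zero at $a=0$. Recall that $Y_0=\tilde\chi Y_0$, that $\tilde\chi-\tilde\chi(\mathbb H_\infty)$ is localized, and that cutoffs at scale $\ell$ commute with these multipliers up to $O(\ell^{-1})$. It follows that
$$\begin{aligned}&\ell^{-1/2}\|\zeta(x/\ell)(1-\tau_a)Y\|_{\mathfrak L}+\|\Gamma(\tilde Y-Y_0)\|_{\mathfrak L}\\&\qquad\lesssim\varepsilon\|\Gamma Y_0\|_{\mathfrak L}+\varepsilon\ell^{-1/2}R^{0+}\lesssim\varepsilon_* .\end{aligned}\tag{5.10}$$
By (2.2), the first term of (5.9) is thus $\Gamma^*F_1$, with $\|F_1\|_{\mathfrak L}\lesssim\varepsilon_*$, plus an acceptable term. The same argument gives
$$\|\zeta(x/\ell)\mathsf DY\|_{\mathfrak L}\lesssim\varepsilon\ell^{1/2}.\tag{5.11}$$

*The second term.* We have
$$\eta\mathsf D_j=-\tfrac12[\mathbb H,\eta x_j]-x_j\nabla\eta\cdot\mathsf D-\tfrac12\Delta(\eta x_j).$$
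By (5.2) and (5.11), the last two operators contribute $O(\varepsilon^2R^{-1/5+})$ in $\mathfrak S$.

We remove the commutator by (3.2), with $C=-\frac12\eta x_j$. This is the localized Lorentz transformation. The operator $C^\sharp:H^1\to L^2$ has norm $O(\ell)$, so the errors in $\mathfrak S$ are bounded by
$$\ell\Big(\varepsilon\|\partial_\rho\bar p\|_{\mathfrak S}+\|\bar p\|_{\mathfrak A'}\|(\partial_\rho-i\Lambda)Y\|_{\mathfrak S(H^1)}\Big)\lesssim\varepsilon^2R^{-1/10+}.$$
The correction $Y_2=i\bar p_0\cdot C^\sharp Y$ satisfies
$$\|Y_2\|_{\mathfrak A'}\lesssim\varepsilon^2R^{-1/10+},\qquad\|\Gamma Y_2\|_{\mathfrak L}\lesssim\varepsilon\ell^{1/2}\|\bar p\|_{\mathfrak L}\lesssim\varepsilon^2R^{-1/5+}.$$

Since $LR\le\ell^2$, Lemma 2.4 applies to each $(\tilde Y-Y_2)_k$. By (5.8), (5.10) and the last bounds, $\tilde Y-Y_2-Y_0$ is $O(\varepsilon_*)$ both in $\mathfrak A'$ and in the norm $\|\Gamma\cdot\|_{\mathfrak L}$. This gives the required bounds for $Y_0$ in $L^2$.

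All Sobolev norms are equivalent on the range of $\chi$, and $\psi_{\rm lo}=\tau_a\tilde\chi Y_0$. The proof of Proposition 5.1 is complete. ∎

### 5.3. The energy of a cross-section

Estimate (5.1) gives no gain for $k=0$. We recover that case from the conservation laws. Let $\mathcal E(\rho,\theta)=\frac12\|(\Pi_0,\Pi_1,W)\|_{L^2}^2$.

**Lemma 5.2.** *Wherever $\mathsf X\le C_1\varepsilon$,*
$$\Big|\partial_\rho\Big(\rho\mathcal E+\tfrac12\langle\mathbb H_a^{-1}W,V_0\rangle\Big)\Big|\lesssim\varepsilon^2\rho^{-5/4}.$$

*Proof.* By (4.1),
$$\partial_\rho(\rho\mathcal E)=\tfrac12\big(\|W\|^2-\|\Pi_0\|^2-\|\Pi_1\|^2\big)+\partial_\theta\langle\Pi_0,\Pi_1\rangle .$$
With up to two $\theta$-derivatives, $W$ and $V_0$ are $O(\varepsilon\rho^{-1/2+})$. Likewise $V_1$, $p$, $a_\rho$ and $\mathcal N$ are $O(\varepsilon\rho^{-1+})$. So (4.6) gives
$$\Pi_0=\mathcal D_a^*\mathbb H_a^{-1}(V_0^{\mathcal B},0)+O(\varepsilon\rho^{-1+}),\qquad \Pi_1=\mathcal D_a^*\mathbb H_a^{-1}(0,V_0^E)+O(\varepsilon\rho^{-1+}).$$
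The two main terms are orthogonal. Therefore
$$\partial_\rho(\rho\mathcal E)=\tfrac12\big(\|W\|^2-\langle\mathbb H_a^{-1}V_0,V_0\rangle\big)+O(\varepsilon^2\rho^{-3/2+}).$$
By (4.5), the first term on the right equals $-\frac12\partial_\rho\langle\mathbb H_a^{-1}W,V_0\rangle$, up to an error of the same size. ∎

### 5.4. Proof of Theorem 1.2

We choose $L$, $C_1$, $R_0$ and $C_2$ large, in this order. We then set $\varepsilon=C_2\varepsilon_0$ and take $\varepsilon_0$ small.

*Local theory.* In the temporal gauge, $(\phi,A,D\phi,F)$ solves a semilinear symmetric hyperbolic system with polynomial nonlinearity. Its solutions propagate at speed at most one. They continue as long as $|\phi|$, $|D\phi|$ and $|F|$ stay bounded, since $A$ is a time integral of $F$.

The part of $\{t\geq t_0,\ |(x,y)|\le t-1\}$ below a hyperboloid $\rho=\text{const}$ is bounded. By the algebra property of Gevrey spaces, the perturbation is $O_{R_0}(\varepsilon_0)$ in a Gevrey class of index $\sigma_0$ up to $\rho=R_0$. The change of coordinates and the construction (4.3) are analytic. As $\sigma_0<\sigma$, we obtain
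$$\mathsf N(R_0)\le C(R_0)\varepsilon_0\le\varepsilon .$$

*Induction.* Suppose that $\mathsf N(R)\le\varepsilon$ for $R=R_0,LR_0,\dots,L^iR_0$. Proposition 5.1 and a continuity argument give $\mathsf X\le C_1\varepsilon$ on each interval $[R,LR]$. These bounds continue both the solution and (4.3) to $\rho=L^{i+1}R_0$.

The perturbation vanishes for $\rho\le e^{|\theta|}$. Integrating Lemma 5.2 from $\max(R_0,e^{|\theta|})$ gives
$$\rho\mathcal E\le C(R_0)\varepsilon_0^2\,\mathbf 1_{\{e^{|\theta|}\le R_0\}}+C\varepsilon^2\max(R_0,e^{|\theta|})^{-1/4}.\tag{5.12}$$
By (4.1) and (4.9), the quantities $\|U\|_{H^{-1}}^2$ and $|q|$ satisfy the same bound.

The right side of (5.12) is integrable in $\theta$, and the characteristics of (4.8) are $\theta\pm\log\rho=\text{const}$. Hence
$$\sup_\theta\big(\|U\|_{H^{-1}}+|\mathbf a|\big)\le C(R_0)(\varepsilon_0+\varepsilon^2)+C\varepsilon R_0^{-1/8}.\tag{5.13}$$

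We now estimate $\mathsf N(LR)$ for $R=L^iR_0$. Passing to the shorter intervals $J$ costs at most $L^{\kappa/2}$.

- For $k\ge1$, (5.1) gains the factor $L^{-\kappa k}$.
- For the $H^s$ part of the term $k=0$, the change of weight in $\mathcal H$ gains $L^{-\kappa}$.
- The rest of the term $k=0$ is bounded by (5.13) and the term $k=1$.

With an absolute constant $C_0'$, we conclude that
$$\mathsf N(LR)\le C_0'L^{-\kappa/2}\varepsilon+C\varepsilon R_0^{-1/20}+C(R_0)(\varepsilon_0+\varepsilon^2)\le\varepsilon .$$
This closes the induction, so the solution is global.

*Conclusion.* By (5.12) and the first line of (4.6),
$$\|u\|_{H^1}+\|(\Pi_0,\Pi_1,E)\|_{L^2}\lesssim\mathcal E^{1/2}\lesssim\varepsilon_0\rho^{-1/2}.$$
The bound on $a$ is (5.13). The bound on $e_\alpha a$ follows from $|\partial_\theta\mathbf a|\lesssim\varepsilon\rho^\kappa$ and $\rho a_\rho=\beta_\theta-q_0$. Finally, $\|U\|_{H^s}\lesssim\varepsilon\rho^\kappa$ and (4.6) give the $L^\infty$ bounds. ∎
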